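\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\AVR}{\mathrm{AVR}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cont}{cont}

\allowdisplaybreaks[4]
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Betti numbers and $k$-Ricci curvature]{A comparison theorem with applications to Betti numbers under lower $k$-Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

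\subjclass[2020]{53C20, 53C23}
\keywords{Intermediate Ricci curvature, Gromov's Betti number theorem, Euclidean volume growth, finite topological type}

\begin{abstract}
We prove a comparison theorem that takes the place of Toponogov's theorem in critical point theory when only the $k$-Ricci curvature is bounded below. It follows that the Betti numbers of degrees $i\le N-k$ and $i\ge k$ of a closed $N$-manifold are controlled by lower bounds on the $k$-Ricci curvature and the volume and an upper bound on the diameter. For $k\le (N+1)/2$ this bounds the total Betti number. In the same range, a complete manifold with nonnegative $k$-Ricci curvature and Euclidean volume growth has finitely generated homology. Both conclusions are known to fail for Ricci curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic theme of comparison geometry is that a lower curvature bound limits the size of the homology. In 1981, Gromov \cite{Gr} proved that a closed Riemannian manifold $M^N$ with $\sec\ge -1$ and diameter at most $D$ satisfies
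\[
\sum_{i=0}^N b_i(M;\F)\le C(N,D)
\]
for every field $\F$. His proof combines a covering argument with the critical point theory of distance functions, which rests on Toponogov's theorem; see also \cite{Ab,Ch}. In 1988, Grove-Petersen \cite{GP} showed that only finitely many homotopy types occur if the volume is bounded below as well.

Ricci curvature behaves differently. In 1989, Sha-Yang \cite{SY} constructed manifolds of a fixed dimension with positive Ricci curvature and arbitrarily large Betti numbers. A lower volume bound restores control of the fundamental group, by a theorem of Anderson \cite{An}, but not of the higher homology. Indeed, in 1997 Perelman \cite{Pe} found closed $4$-manifolds with positive Ricci curvature, bounded diameter, volume bounded below and $b_2\to\infty$.

The noncompact picture is parallel. Write $|\cdot|$ for volume and $\omega_N$ for the volume of the Euclidean unit ball. A complete manifold $M^N$ of nonnegative Ricci curvature has \emph{Euclidean volume growth} if
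\[
\AVR(M):=\lim_{r\to\infty}\frac{|B_r(o)|}{\omega_Nr^N}>0 .
\]
In 2000, Menguy \cite{Me} constructed such a $4$-manifold with infinite second Betti number. Theorems asserting finite topological type, beginning with Abresch-Gromoll \cite{AG} and Shen \cite{Sh96}, need further hypotheses, typically a lower bound on the sectional curvature or the conjugate radius together with a growth restriction; see also \cite{dCX}.

The $k$-Ricci curvatures of Bishop-Crittenden \cite{BC} connect the two theories. For $1\le k\le N-1$, we write $\Ric_k\ge k\delta$ if
\[
\sum_{i=1}^kR(e_i,v,v,e_i)\ge k\delta
\]
for all orthonormal vectors $v,e_1,\dots,e_k$. The case $k=1$ is a bound on the sectional curvature, the case $k=N-1$ is a bound on the Ricci curvature, and the condition weakens as $k$ increases. In 2023, Reiser-Wraith \cite{RW} showed that Gromov's theorem fails for $\Ric_k>0$ when $\lfloor N/2\rfloor+2\le k\le N-1$. This leaves the lower half of the scale, and leads to the following problem. For which $k\ge2$ do bounds on $\Ric_k$, the diameter and the volume control the total Betti number, and for which $k\geq 2$ do $\Ric_k\ge0$ and Euclidean volume growth force finite homology? For $N\ge4$ we know of no published positive answer for any such $k$. We give a positive answer to both parts for all $k\le (N+1)/2$.

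Our proof of Theorem \ref{thm:open}(i) uses an idea from recent work of Pan-Yi \cite{PY} on the Heintze-Karcher comparison \cite{HK}. Using a device of Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS}, they factored the Jacobian of the map $(x,y)\mapsto\exp_x(\nabla u+y)$ on the normal bundle of a submanifold $\Sigma^k$. One factor is the Jacobian of the ambient exponential map. The other is the determinant of a tensor at the foot point, made from the Hessian of the squared distance on $T_x\Sigma$, the second fundamental form and the Hessian of the potential $u$. For normal geodesics this tensor is controlled by $\Ric_k$ alone, whatever the codimension. The factorization was developed further by Kwong-Lee-Ricci \cite{KLR}.

In our setting there is no submanifold. If a minimum of smooth functions has a critical point of index at most $N-k$, then there is a $k$-plane on which the Hessian is nonnegative and which is orthogonal to the gradients of the minimizing functions. This plane is analogous to $T_x\Sigma$. To exclude it, we estimate the Hessian on it and choose a potential so that the trace is negative. With the potential at the far end of the geodesic, the factorization of Pan-Yi does this directly (Theorem \ref{thm:endpoint}). With the potential spread along the initial part of the geodesic, a second variation argument gives the following comparison theorem.

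\begin{theorem}\label{thm:comparison}
For each $k\ge1$ there is $\varepsilon_k\in(0,1/20)$ with the following property. Let $M^N$, $N>k$, be a complete Riemannian manifold with $\Ric_k\ge-k$, and let $q\in M$. Suppose that every point $x$ with $1/10\le d(q,x)\le5$ lies within distance $\varepsilon_k$ of a minimal geodesic of length $10$ issuing from $q$. Then there are compact smooth domains $W_0\subset W_1$ with
\[
W_0\subset B_{1/2}(q),\qquad B_3(q)\subset W_1\subset B_4(q),
\]
such that $W_1$ is obtained from $W_0$ by attaching handles of index at least $N-k+1$.
\end{theorem}

No volume assumption is made here. For $k=1$, Toponogov's theorem shows that $d(q,\cdot)$ has no critical points in the annulus. For $k=N-1$, the theorem says that no new loop appears there, which is close to Sormani's uniform cut lemma \cite{So}. Her proof passes to the universal cover, a step that has no counterpart in higher degrees.

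Combining Theorem \ref{thm:comparison} with Gromov's covering argument, we obtain our main result.

\begin{theorem}\label{thm:closed}
Let $M^N$ be a closed Riemannian manifold with $\Ric_k\ge-k$ and diameter at most $D$, where $1\le k\le N-1$. Then, for every field $\F$,
\begin{equation}\label{eq:closed}
b_i(M;\F)\le C(N,D)\,|M|^{-\gamma}\qquad\text{if } i\le N-k \text{ or } i\ge k,
\end{equation}
where $\gamma>0$ depends only on $N$.
\end{theorem}

When $k\le (N+1)/2$, the two ranges contain every degree.

\begin{cor}\label{cor:total}
Let $k\le (N+1)/2$. The closed $N$-manifolds with $\Ric_k\ge-k$, diameter at most $D$ and volume at least $v>0$ have total Betti number at most $C(N,D,v)$ over every field.
\end{cor}

\begin{rem}
Products of Perelman's examples with a flat torus show that, for $k=N-1$, no further degree can be added in \eqref{eq:closed}. In particular, in dimension $4$ the conclusion of Corollary \ref{cor:total} holds exactly for $k\le 2$.
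\end{rem}

We turn to noncompact manifolds. Menguy's example has $N=4$ and $k=3$, and its homology is infinite in degree $2$. This is the only degree omitted by the next theorem in that case.

\begin{theorem}\label{thm:open}
Let $M^N$ be a complete Riemannian manifold with $\Ric_k\ge0$ and Euclidean volume growth, where $1\le k\le N-1$.

\smallskip
{\rm(i)} Every compact subset of $M$ lies in a compact smooth domain built from handles of index at most $k-1$. In particular, $H_i(M;\Z)=0$ for $i\ge k$.

\smallskip
{\rm(ii)} The groups $H_i(M;\Z)$ with $i\le N-k$ are finitely generated. Moreover, for every field $\F$ and some $\gamma=\gamma(N)$,
\begin{equation}\label{eq:open}
\sum_{i=0}^{N-k}b_i(M;\F)\le\AVR(M)^{-\gamma}.
\end{equation}
\end{theorem}

\begin{cor}\label{cor:type}
If in addition $k\le (N+1)/2$, then $H_*(M;\Z)$ is finitely generated and the total Betti number of $M$ is at most $\AVR(M)^{-\gamma}$. If also $N\ge6$, the universal cover of $M$ is diffeomorphic to the interior of a compact manifold with boundary.
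\end{cor}

Part (i) of Theorem \ref{thm:open} is related to the results of Shen \cite{Sh93,Sh96} for strictly positive curvature, and the local topology under lower $k$-Ricci bounds has recently been studied by Reiser-Zarei \cite{RZ}. Our main contribution concerns the degrees $i\le N-k$. The Morse theory of partially convex functions that we use goes back to Sha \cite{Sha} and Wu \cite{Wu}.

The volume enters the proof of Theorem \ref{thm:closed} only to limit the number of scales at which Theorem \ref{thm:comparison} does not apply. We have not been able to remove it, so the following question remains open.

\begin{question}
Does Corollary \ref{cor:total} hold without the lower bound on the volume?
\end{question}

Section \ref{sec:prelim} collects the tools. In Section \ref{sec:comparison} we prove the two comparison theorems. Inequality \eqref{eq:closed} is proved in Section \ref{sec:closed}. Sections \ref{sec:open1} and \ref{sec:open2} treat the two parts of Theorem \ref{thm:open}, and the latter also contains the proof of Corollary \ref{cor:type}.

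\section{Preliminaries}\label{sec:prelim}

All manifolds are connected, complete and without boundary, and $1\le k\le N-1$. We write $d_q=d(q,\cdot)$, $B_r(q)$ for the open ball, and $D^2$ for the Hessian. If $A$ is a symmetric bilinear form and $P$ is a subspace, $\tr_PA$ is the trace of $A$ on $P$.

\begin{lem}\label{lem:trace}
If $\Ric_k\ge-k$, then
\[
\sum_{i=1}^{k+1}R(e_i,v,v,e_i)\ge-(k+1)|v|^2
\]
for all orthonormal $e_1,\dots,e_{k+1}$ and all $v$, orthogonal to them or not.
\end{lem}

\begin{proof}
Let $|v|=1$. The sum is at least the sum of the $k+1$ smallest eigenvalues of the form $R(\cdot,v,v,\cdot)$, which has $v$ in its kernel. The latter sum is the trace on a $k$-plane or a $(k+1)$-plane in $v^\perp$.
\end{proof}

Put $\varrho(x,y)=\frac12d(x,y)^2$. If $y$ is not a cut point of $x$, then $\varrho$ is smooth near $(x,y)$. In that case let $\mathcal E:T_yM\to T_xM$ be the differential of $\Exp_y$ at the shortest preimage of $x$. We need two known facts.

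\begin{lem}[Bishop, {\cite[pp.~253--255]{BC}}; see also {\cite[Section 3]{PY}}]\label{lem:bishop}
Let $\Ric_k\ge0$, and suppose that $y$ is not a cut point of $x$. Let $P\subset T_xM$ be a $k$-plane orthogonal to $\nabla_x\varrho$, with orthonormal basis $e_1,\dots,e_k$. Then
\[
\tr_PD^2_{xx}\varrho\le k,\qquad \Delta_y\varrho\le N,\qquad
|\mathcal E^{-1}e_1\wedge\dots\wedge\mathcal E^{-1}e_k|\ge1 .
\]
\end{lem}

\begin{lem}[{\cite[Proposition 2.5]{CMS}}]\label{lem:cut}
If a smooth function touches $\varrho(x,\cdot)$ from below at $y$, then $y$ is not a cut point of $x$.
\end{lem}

The functions that we shall construct are not smooth. The next definition records what is needed to smooth them.

\begin{defn}
Let $C\subset M$ be compact and let $f$ be continuous near $C$. Consider triples $(x,p,A)$, where $x\in C$, $p\in T_xM$, and $A$ is a symmetric bilinear form on $T_xM$. A compact set $\mathcal J$ of such triples is a \textbf{system of upper jets} for $f$ over $C$ if every $x\in C$ occurs in it, and there are $\rho,\Lambda>0$ such that
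\[
f(\Exp_xv)\le f(x)+\langle p,v\rangle+\tfrac12A(v,v)+\Lambda|v|^3
\]
for all $(x,p,A)\in\mathcal J$ and $|v|\le\rho$.
\end{defn}

\begin{lem}\label{lem:smoothing}
Let $\mathcal J$ be a system of upper jets for $f$ over $C$, and let $\varepsilon>0$.

\smallskip
{\rm(i)} Suppose that $|p|\le\Lambda_1$ and $\tr_PA\le\Lambda_2$ for all $(x,p,A)\in\mathcal J$ and all $(k+1)$-planes $P$. Then there is a smooth function $\tilde f$ on $M$ such that, on $C$,
\[
|\tilde f-f|\le\varepsilon,\qquad|\nabla\tilde f|\le\Lambda_1+1,\qquad
\tr_PD^2\tilde f\le\Lambda_2+1
\]
for all $(k+1)$-planes $P$.

\smallskip
{\rm(ii)} Suppose that there are a number $\sigma>0$ and a vector field $X$ on $C$ such that
\begin{equation}\label{eq:criterion}
\tr_PA\le-\sigma+\langle X(x),p\rangle
\end{equation}
for all $(x,p,A)\in\mathcal J$ and all $k$-planes $P\perp p$. Then there is a smooth function $\tilde f$ on $M$ with $|\tilde f-f|\le\varepsilon$ on $C$, all of whose critical points in $C$ are nondegenerate and have index at least $N-k+1$.
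\end{lem}

\begin{proof}
Fix $\eta>0$, and decrease $\rho$ so that it is less than the injectivity radius on $C$ and $\Lambda\rho\le\eta/4$. For $\xi=(x,p,A)\in\mathcal J$, put
\[
F_\xi(\Exp_xv)=f(x)+\langle p,v\rangle+\tfrac12A(v,v)+\tfrac\eta2|v|^2
\qquad(|v|\le\rho/2).
\]
Using a fixed cutoff function of $|v|$, interpolate between this expression and the constant $\max_Cf+1$ on $\rho/2\le|v|\le\rho$, and extend by that constant. Then $F_\xi$ is smooth on $M$ and depends continuously on $\xi$ with all its derivatives. On $C$ we have $F_\xi\ge f$, with equality only at $x$.

Let $\nu$ be a probability measure of full support on $\mathcal J$. For $\beta>0$, define a function $f_\beta$ and probability measures $\lambda_{\beta,y}$ on $\mathcal J$ by
\[
f_\beta=-\frac1\beta\log\int e^{-\beta F_\xi}\,d\nu(\xi),\qquad
d\lambda_{\beta,y}=e^{-\beta(F_\xi(y)-f_\beta(y))}\,d\nu .
\]
By compactness, $f_\beta\to\min_\xi F_\xi=f$ uniformly on $C$ as $\beta\to\infty$. At a point $y$,
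\begin{align}
\nabla f_\beta&=\int\nabla F_\xi\,d\lambda_{\beta,y},\notag\\
D^2f_\beta(e,e)&=\int D^2F_\xi(e,e)\,d\lambda_{\beta,y}
-\beta\int\langle\nabla F_\xi-\nabla f_\beta,e\rangle^2\,d\lambda_{\beta,y}.\label{eq:softmin}
\end{align}
If $\beta_l\to\infty$ and $y_l\to x$ in $C$, then every weak limit $\lambda$ of $\lambda_{\beta_l,y_l}$ is carried by the set where $F_\xi(x)=f(x)$. This is the set of jets based at $x$. For these jets, $\nabla F_\xi(x)=p$ and $D^2F_\xi(x)=A+\eta\langle\cdot,\cdot\rangle$.

$1^\circ$. For (i), take $(k+1)\eta<1$. If the asserted bounds failed for $f_{\beta_l}$ at $y_l$, with $\beta_l\to\infty$, then passing to the limit in these formulas would contradict the hypothesis. So $f_\beta$ works for large $\beta$.

$2^\circ$. For (ii), take $k\eta<\sigma$. We claim that, for large $\beta$, the trace of $D^2f_\beta$ is negative on every $k$-plane at every critical point in $C$. Otherwise there are $\beta_l\to\infty$, critical points $y_l\to x$ of $f_{\beta_l}$, and $k$-planes $P_l\to P$ with $\tr_{P_l}D^2f_{\beta_l}\ge0$. For a weak limit $\lambda$ as above,
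\[
\int p\,d\lambda=0,\qquad\int\tr_PA\,d\lambda+k\eta\ge0 .
\]
The trace on $P_l$ of the last term in \eqref{eq:softmin} stays bounded, and hence $P\perp p$ for $\lambda$-almost every jet. Integrating \eqref{eq:criterion} now gives $\int\tr_PA\,d\lambda\le-\sigma$, a contradiction.

The property just proved persists under $C^2$-small perturbations, so a nearby Morse function has it too. At each of its critical points in $C$, the Hessian has at most $k-1$ nonnegative eigenvalues.
\end{proof}

Finally, we recall Gromov's covering lemma in a form that involves only the low degrees. Fix a field $\F$ and put $m=N-k$. For open sets $U\subset U'$, let
\begin{align*}
\rk(U,U')&=\sum_{i=0}^m\operatorname{rank}\big(H_i(U;\F)\to H_i(U';\F)\big),\\
\cont(p,r)&=\rk\big(B_r(p),B_{10r}(p)\big).
\end{align*}
The number $\rk(U,U')$ does not increase if $U$ is made smaller or $U'$ is made larger.

\begin{lem}[Gromov \cite{Gr}; see also \cite{Ab,Ch}]\label{lem:cover}
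Let $p_1,\dots,p_l\in M$ and $\rho>0$. Put $U^t_\alpha=B_{20^t\rho}(p_\alpha)$ and $U^t=\bigcup_\alpha U^t_\alpha$. Then
\[
\rk(U^0,U^{m+1})\le(m+1)\,2^l\,\Gamma,\qquad
\Gamma:=\max_{\alpha,\ 0\le t\le m}\cont(p_\alpha,20^t\rho).
\]
\end{lem}

\begin{proof}
For a nonempty set $S$ of indices, put $U^t_S=\bigcap_{\alpha\in S}U^t_\alpha$. If $U^t_S\ne\emptyset$ and $\alpha\in S$, then
\[
U^t_S\subset B_{20^t\rho}(p_\alpha)\subset B_{10\cdot20^t\rho}(p_\alpha)\subset U^{t+1}_S .
\]
Hence $\rk(U^t_S,U^{t+1}_S)\le\Gamma$ for $t\le m$.

Fix $i\le m$. The Mayer-Vietoris spectral sequence gives a filtration
\[
0=F^t_{-1}\subset F^t_0\subset\dots\subset F^t_i=H_i(U^t),
\]
in which $F^t_s/F^t_{s-1}$ is a subquotient of $\bigoplus_{\#S=s+1}H_{i-s}(U^t_S)$. All of this is natural with respect to the inclusions $U^t_\alpha\subset U^{t+1}_\alpha$. So the elements of $F^t_s$ that map into $F^{t+1}_{s-1}$ form a subspace of codimension at most $\binom l{s+1}\Gamma$. Apply this with $s=i-t$ for $t=0,\dots,i$. It shows that the kernel of $H_i(U^0)\to H_i(U^{i+1})$ has codimension at most $2^l\Gamma$. Summing over $i$ gives the result.
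\end{proof}

\section{Comparison theorems}\label{sec:comparison}

We begin with a potential placed at the far end of the geodesic. The computation is the factorization of \cite[Section 3]{PY}, with a $k$-plane in place of the tangent space of a submanifold.

\begin{theorem}\label{thm:endpoint}
Let $\Ric_k\ge0$ and let $\Omega\subset M$ be a bounded open set. Let $U\in C(\overline\Omega)\cap C^\infty(\Omega)$ satisfy $\Delta U\le-(N-k)-\sigma$ for some $\sigma>0$, and put
\[
g(x)=\min_{y\in\overline\Omega}\big(\varrho(x,y)+U(y)\big).
\]
Let $C$ be a compact set such that, for $x\in C$, all minimizers $y$ lie in $\Omega$. Then $g$ is a uniform limit on $C$ of smooth functions whose critical points in $C$ are nondegenerate and have index at least $N-k+1$.
\end{theorem}

\begin{proof}
Put $G(x,y)=\varrho(x,y)+U(y)$. The minimizing pairs $(x,y)$ with $x\in C$ form a compact subset of $C\times\Omega$. By Lemma \ref{lem:cut}, $G$ is smooth near this set. At such a pair we have $\nabla_yG=0$ and $H:=D^2_{yy}G\ge0$. Put $H_\sigma=H+\frac\sigma{2N}I$. This operator is positive definite, and Lemma \ref{lem:bishop} gives
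\begin{equation}\label{eq:trH}
\tr H_\sigma\le N+\Delta U+\frac\sigma2\le k-\frac\sigma2 .
\end{equation}

Differentiating the identity $\Exp_y(-\nabla_y\varrho(x,y))=x$ with respect to $x$, we find that the derivative of $\nabla_y\varrho$ in the direction $e\in T_xM$ is $-\mathcal E^{-1}e$. Therefore
\[
D^2G\big((e,w),(e,w)\big)=D^2_{xx}\varrho(e,e)-2\langle\mathcal E^{-1}e,w\rangle+\langle Hw,w\rangle .
\]
Let $Y=H_\sigma^{-1}\mathcal E^{-1}$. Since $g(\Exp_xv)\le G(\Exp_xv,\Exp_yYv)$, the triples $(x,p,A)$ given by
\[
p=\nabla_x\varrho,\qquad A(e,e)=D^2G\big((e,Ye),(e,Ye)\big)
\]
form a system of upper jets for $g$ over $C$. As $H\le H_\sigma$,
\[
A(e,e)\le D^2_{xx}\varrho(e,e)-\langle\mathcal E^{-1}e,H_\sigma^{-1}\mathcal E^{-1}e\rangle .
\]

Let $P\perp p$ be a $k$-plane. Choose an orthonormal basis $e_i$ of $P$ such that $\mathcal E^{-1}e_i=a_iw_i$, with $a_i>0$ and the $w_i$ orthonormal. Lemma \ref{lem:bishop} gives $\prod a_i\ge1$, and so $\sum a_i\ge k$. Two applications of the Cauchy-Schwarz inequality yield
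\[
\sum_{i=1}^ka_i^2\langle w_i,H_\sigma^{-1}w_i\rangle
\ge\sum_{i=1}^k\frac{a_i^2}{\langle w_i,H_\sigma w_i\rangle}
\ge\frac{k^2}{\tr H_\sigma}.
\]
By \eqref{eq:trH} and Lemma \ref{lem:bishop},
\[
\tr_PA\le k-\frac{k^2}{k-\sigma/2}\le-\frac\sigma2 .
\]
Now apply Lemma \ref{lem:smoothing}(ii) with $X=0$.
\end{proof}

Next we let the potential act along the curve. Let $V(\tau,y)=w(\tau)\psi(y)$, where $w$ is Lipschitz on $[0,1]$ and $\psi$ is smooth and bounded. For a nonempty closed set $E\subset M$, put
\[
\mathcal S(c)=\int_0^1\Big(\tfrac12|c'|^2+V(\tau,c)\Big)d\tau,\qquad
f(x)=\min\{\mathcal S(c):c(0)=x,\ c(1)\in E\}.
\]
The minimum is attained and $f$ is continuous. Minimizers are $C^2$ and satisfy $D_\tau c'=\nabla V$. Those starting in a compact set $C$ form a compact family in $C^2$.

Suppose that, for each such minimizer $c$ and each $v\in T_{c(0)}M$, we are given a Lipschitz field $Z_v$ along $c$ with $Z_v(0)=v$ and $Z_v(1)=0$. We require $Z_v$ to be linear in $v$ and to depend continuously on $c$ in the Lipschitz norm. The curve $\tau\mapsto\Exp_{c(\tau)}Z_v(\tau)$ is a competitor for $f(\Exp_{c(0)}v)$. By the first and second variation formulas, the triples $(x,p,A)$ with $x=c(0)$, $p=-c'(0)$ and
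\begin{equation}\label{eq:jets}
A(v,v)=\int_0^1\Big(|D_\tau Z_v|^2-R(Z_v,c',c',Z_v)+D^2V(Z_v,Z_v)\Big)d\tau
\end{equation}
form a system of upper jets for $f$ over $C$. The cubic remainder is uniform by compactness.

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Put
\[
\mathcal A=\{1/10\le d_q\le5\},\qquad C=\{1/4\le d_q\le4\},\qquad \varepsilon=2\varepsilon_k .
\]
If $\mathcal A$ is empty, take $W_0=W_1=M$. Otherwise $E=\{d_q\ge10\}$ is nonempty. The function $d_q+d(\cdot,E)-10$ is nonnegative and $2$-Lipschitz, and it vanishes on the minimal geodesics of length $10$ from $q$. Hence
\begin{equation}\label{eq:excess}
10-d_q\le d(\cdot,E)\le10-d_q+\varepsilon\qquad\text{on }\mathcal A .
\end{equation}

$1^\circ$. \emph{The potential.} Apply \eqref{eq:jets} to $\frac12d(\cdot,E)^2$ over $\mathcal A$, with $V=0$ and with $Z_v$ equal to $1-\tau$ times a parallel field. The resulting jets have $|p|\le10$. By Lemma \ref{lem:trace}, they satisfy
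\[
\tr_PA\le(k+1)\Big(1+\frac{100}3\Big)
\]
on all $(k+1)$-planes. Lemma \ref{lem:smoothing}(i) and \eqref{eq:excess} provide a smooth function $\psi$ such that, on $\mathcal A$,
\begin{equation}\label{eq:psi}
\Big|\psi-\tfrac12(10-d_q)^2\Big|\le11\varepsilon,\qquad
|\nabla\psi|\le11,\qquad
\tr_PD^2\psi\le36(k+1)
\end{equation}
for all $(k+1)$-planes $P$. On $\mathcal A$ the values of $\psi$ lie in $[11,52]$. After composing with a function that is the identity on $[10,55]$, we may assume that $0\le\psi\le60$ on $M$.

$2^\circ$. \emph{The modified distance function.} Let $\kappa\ge1$ and $L>0$ be constants to be chosen, with $s:=\kappa L$ small. The symbol $O(\cdot)$ will refer to constants depending only on $k$. Put $w(\tau)=\max\{1-\tau/L,0\}$ and
\[
f(x)=\min\Big\{\int_0^1\Big(\tfrac12|c'|^2+\kappa w(\tau)\psi(c)\Big)d\tau:\ c(0)=x,\ c(1)=q\Big\}.
\]
Then
\begin{equation}\label{eq:fclose}
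\tfrac12d_q^2\le f\le\tfrac12d_q^2+30s .
\end{equation}

Let $x\in C$, let $r=d_q(x)$, and let $c$ be a minimizer for $f(x)$. By \eqref{eq:fclose},
\[
r^2\le\int_0^1|c'|^2\,d\tau\le r^2+60s .
\]
For small $s$, the arc $c|_{[0,L]}$ thus has length less than $1/10$ and stays in $\mathcal A$. From $D_\tau c'=\kappa w\nabla\psi$ we get $|D_\tau c'|\le11\kappa$ on $[0,L]$ and $D_\tau c'=0$ on $[L,1]$. The speed therefore varies by at most $11s$, and
\begin{equation}\label{eq:speed}
|c'|=r+O(s),\qquad 1/5\le|c'|\le5 .
\end{equation}

$3^\circ$. \emph{The potential increases along $c$.} Put $h(\tau)=\psi(c(\tau))$. We claim that, if $s$ is small and $\varepsilon\le L/110$, then
\begin{equation}\label{eq:gain}
h(L)-h(0)\ge L .
\end{equation}
Compare $c$ with a minimal geodesic from $x$ to $q$ parametrized on $[0,1]$. On $[0,L]$, both curves stay in $\mathcal A$ and have length at most $5L$. So the values of $\psi$ along them differ there by at most $110L$. Since $c$ is a minimizer,
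\[
\int_0^1|c'|^2\,d\tau\le r^2+110\kappa L^2 .
\]
On the other hand, with $a=r-d_q(c(L))$,
\[
\int_0^1|c'|^2\,d\tau\ge\frac{a^2}L+\frac{(r-a)^2}{1-L}=r^2+\frac{(a-rL)^2}{L(1-L)} .
\]
Hence $|a-rL|\le L\sqrt{110s}$. As $r\ge1/4$, this gives $a\ge L/5$ for small $s$. By \eqref{eq:psi} and $r\le4$,
\[
h(L)-h(0)\ge\tfrac12(10-r+a)^2-\tfrac12(10-r)^2-22\varepsilon\ge6a-22\varepsilon\ge L .
\]

$4^\circ$. \emph{The trace at the foot point.} Let $T=c'/|c'|$. For $v\in T_xM$, let $Y_v$ solve
\[
D_\tau Y_v=\langle Y_v,T\rangle D_\tau T-\langle Y_v,D_\tau T\rangle T,\qquad Y_v(0)=v .
\]
This transport is an isometry and preserves $\langle Y_v,T\rangle$. Let $\chi=1$ on $[0,L]$ and $\chi=(1-\tau)/(1-L)$ on $[L,1]$. We use the jets \eqref{eq:jets} of $f$ over $C$ with $Z_v=\chi Y_v$.

Let $P$ be a $k$-plane orthogonal to $p=-c'(0)$, with orthonormal basis $e_1,\dots,e_k$. The fields $Y_i=Y_{e_i}$ are orthonormal and orthogonal to $T$. We estimate the three terms in \eqref{eq:jets}. On $[0,L]$ we have $\sum_i|D_\tau Y_i|^2\le|D_\tau T|^2=O(\kappa^2)$, and on $[L,1]$ the fields $Y_i$ are parallel. Thus
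\[
\int_0^1\sum_i|D_\tau Z_{e_i}|^2\,d\tau\le2k+\kappa\,O(s).
\]
Next, $\Ric_k\ge-k$ and \eqref{eq:speed} give
\[
-\int_0^1\sum_iR(Z_{e_i},c',c',Z_{e_i})\,d\tau\le25k .
\]
For the last term, apply \eqref{eq:psi} to the $(k+1)$-plane spanned by $T,Y_1,\dots,Y_k$:
\[
\sum_iD^2\psi(Y_i,Y_i)\le36(k+1)-D^2\psi(T,T)\qquad\text{on }[0,L].
\]

We integrate $D^2\psi(T,T)$ by parts, as in the weighted geodesic argument of Schoen-Yau \cite{ScY}. On $[0,L]$,
\[
h''=|c'|^2D^2\psi(T,T)+\kappa w|\nabla\psi|^2,\qquad h'=O(1),\qquad(|c'|^{-2})'=O(\kappa).
\]
Using $w(0)=1$, $w(L)=0$ and $w'=-1/L$, and then \eqref{eq:speed} and \eqref{eq:gain}, we get
\begin{align*}
-\int_0^Lw\,D^2\psi(T,T)\,d\tau
&=-\int_0^Lw|c'|^{-2}h''\,d\tau+O(s)\\
&=|c'(0)|^{-2}h'(0)-\frac1L\int_0^L|c'|^{-2}h'\,d\tau+O(s)\\
&=r^{-2}\Big(h'(0)-\frac{h(L)-h(0)}L\Big)+O(s)\\
&\le-r^{-2}\langle\nabla\psi(x),p\rangle-\frac1{16}+O(s).
\end{align*}
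Since $L\le s$, adding the three terms gives
\[
\tr_PA\le27k+\kappa\Big(C_ks-\frac1{16}\Big)+\langle X(x),p\rangle,\qquad
X:=-\kappa\,d_q^{-2}\,\nabla\psi,
\]
where $C_k$ depends only on $k$.

We now fix the constants. Choose $s$ small enough for the preceding steps, with $C_ks\le1/32$ and $30s\le1/200$. Then put
\[
\kappa=32(27k+1),\qquad L=s/\kappa,\qquad\varepsilon_k=L/220 .
\]
With these choices, \eqref{eq:criterion} holds with $\sigma=1$.

$5^\circ$. \emph{The handles.} By Lemma \ref{lem:smoothing}(ii) and \eqref{eq:fclose}, there is a smooth function $\tilde f$ with $|\tilde f-\frac12d_q^2|\le1/100$ on $C$, whose critical points in $C$ are nondegenerate and have index at least $N-k+1$. Choose regular values $t_0\in(1/20,1/10)$ and $t_1\in(5,7)$, and put
\[
W_j=B_{1/4}(q)\cup\{x\in C:\tilde f(x)\le t_j\},\qquad j=0,1 .
\]
These domains satisfy the required inclusions. The set $\{x\in C:t_0\le\tilde f(x)\le t_1\}$ is compact and lies in the interior of $C$. Morse theory now gives the conclusion.
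\end{proof}

\section{Proof of inequality \eqref{eq:closed}}\label{sec:closed}

In order to treat the closed and the noncompact cases together, we assume here that $\Ric_k\ge-kK$, where $K\in\{0,1\}$. A radius $r>0$ is called \emph{admissible} if $Kr\le1$. Let $V(r)$ be the volume of a ball of radius $r$ in the $N$-dimensional space form of curvature $-K$, and put
\[
\vartheta(q,r)=\log\frac{V(r)}{|B_r(q)|}.
\]
By the Bishop-Gromov theorem, $\vartheta(q,r)$ is nonnegative and nondecreasing in $r$.

\begin{lem}\label{lem:conical}
There is $\delta=\delta(N)>0$ with the following property. Let $r$ be admissible and suppose that
\begin{equation}\label{eq:conical}
\vartheta(q,20r)-\vartheta(q,r/20)\le\delta .
\end{equation}
Then for $i\le N-k$ and any coefficients, every $i$-cycle in $B_{3r}(q)$ is homologous in $B_{4r}(q)$ to a cycle in $B_{r/2}(q)$.
\end{lem}

\begin{proof}
Rescale so that $r=1$. Then $\Ric_k\ge-k$, and $V$ refers to a model of curvature in $[-1,0]$. Attaching handles of index greater than $i$ induces a surjection on $H_i$. So it is enough to verify the hypothesis of Theorem \ref{thm:comparison}.

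For a unit vector $\xi\in T_qM$, let $j(t,\xi)$ be the ratio of the polar volume density to that of the model, set equal to zero from the cut point on. It is nonincreasing in $t$. Let $a(t)$ be its average over $\xi$, and let $b(t)=|B_t(q)|/V(t)$. Then $a(1/20)\le b(1/20)$, and
\[
a(10)\big(V(20)-V(10)\big)\ge|B_{20}(q)|-|B_{10}(q)|\ge b(20)V(20)-b(1/20)V(10).
\]
Since $V(20)\ge2V(10)$, these inequalities and \eqref{eq:conical} give
\[
a(1/20)-a(10)\le2\big(b(1/20)-b(20)\big)\le2(e^\delta-1)\,b(20).
\]

Let $\mathcal Z$ be the set of points with $1/20\le d_q\le6$ that lie on no minimal geodesic of length $10$ from $q$. The directions that meet $\mathcal Z$ before their cut point have $j(10,\xi)=0$. Hence
\[
|\mathcal Z|\le V(6)\big(a(1/20)-a(10)\big)\le2(e^\delta-1)\,|B_{20}(q)| .
\]
If $1/10\le d_q(x)\le5$, then $B_{\varepsilon_k}(x)\subset\{1/20\le d_q\le6\}$, and the Bishop-Gromov theorem gives
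\[
|B_{\varepsilon_k}(x)|\ge\frac{V(\varepsilon_k)}{V(25)}\,|B_{20}(q)|\ge c(N)\,|B_{20}(q)| .
\]
For small $\delta=\delta(N)$, this ball is not contained in $\mathcal Z$, as required.
\end{proof}

We now follow Gromov's induction, with his count of critical points replaced by the quantity
\[
\Theta(p,r)=\sup\{\vartheta(q,20r):d(p,q)\le4r\}.
\]

\begin{prop}\label{prop:content}
There is $\gamma=\gamma(N)>0$ such that
\[
\cont(p,r)\le e^{\gamma\Theta(p,r)}
\]
for all $p\in M$ and all admissible $r$.
\end{prop}

\begin{proof}
Call $(p,r)$ \emph{compressible} if some $q\in B_{2r}(p)$ satisfies \eqref{eq:conical}.

$1^\circ$. Suppose that $(p,r)$ is compressible, and let $q$ be such a point. Then
\[
B_r(p)\subset B_{3r}(q)\subset B_{4r}(q)\subset B_{5r}(q)\subset B_{10r}(p).
\]
By Lemma \ref{lem:conical} and the monotonicity of $\vartheta$,
\[
\cont(p,r)\le\cont(q,r/2),\qquad\Theta(q,r/2)\le\Theta(p,r).
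\]
Repeat this step as long as possible. The centers remain in $B_{4r}(p)$. If the process never stops, the balls eventually lie within the injectivity radius, and $\cont(p,r)\le1$. Otherwise we reach an incompressible pair, without decreasing $\cont$ or increasing $\Theta$.

$2^\circ$. Suppose that $(p,r)$ is incompressible. Then $\vartheta(q,r/20)\le\Theta(p,r)-\delta$ for every $q\in B_{2r}(p)$. It follows that
\begin{equation}\label{eq:drop}
\Theta(p',r')\le\Theta(p,r)-\delta\qquad\text{for }p'\in B_r(p),\ r'\le r/400 .
\end{equation}
Let $\rho=20^{-m-3}r$, and let $p_1,\dots,p_l$ be a maximal $\rho$-separated subset of $B_r(p)$. The Bishop-Gromov theorem bounds $l$ in terms of $N$. The balls $B_\rho(p_\alpha)$ cover $B_r(p)$, and the concentric balls of radius $20^{m+1}\rho=r/400$ lie in $B_{10r}(p)$. By Lemma \ref{lem:cover}, there is $C_1=C_1(N)\ge2$ such that
\[
\cont(p,r)\le C_1\sup\{\cont(p',r'):p'\in B_r(p),\ r'\le r/400\}.
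\]

$3^\circ$. For an integer $n\ge1$, let $c_n$ be the supremum of $\cont(p,r)$ over all $p$ and all admissible $r$ with $\Theta(p,r)<n\delta$. Since $\Theta\ge0$, inequality \eqref{eq:drop} shows that an incompressible pair has $\Theta\ge\delta$. Hence $c_1\le1$ by $1^\circ$. Steps $1^\circ$ and $2^\circ$ give $c_{n+1}\le\max\{1,C_1c_n\}$. Therefore $c_n\le C_1^{\,n-1}$, and we may take $\gamma=\delta^{-1}\log C_1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:closed}]
Take $K=1$. For $r\le1$, the monotonicity of $\vartheta$ gives
\[
\Theta(p,r)\le\log\frac{V(D+20)}{|M|}.
\]
Cover $M$ by balls of radius $\rho=20^{-m}$ centered at a maximal $\rho$-separated set. Their number is bounded in terms of $N$ and $D$. Lemma \ref{lem:cover} and Proposition \ref{prop:content} yield
\[
\sum_{i=0}^{N-k}b_i(M;\F)=\rk(M,M)\le C(N,D)\,|M|^{-\gamma}.
\]

Now let $i\ge k$. If $M$ is orientable or $\F$ has characteristic $2$, then $b_i(M;\F)=b_{N-i}(M;\F)$ by Poincar\'e duality, and $N-i\le N-k$. Otherwise let $\widehat M$ be the orientation cover. It has the same curvature bound, volume $2|M|$, and diameter at most $4D$. By the transfer map, $b_i(M;\F)\le b_i(\widehat M;\F)$, and the orientable case applies to $\widehat M$.
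\end{proof}

\section{Proof of the first part of Theorem \ref{thm:open}}\label{sec:open1}

Let $\Ric_k\ge0$ and $\theta=\AVR(M)>0$. Fix $o\in M$ and put $\varphi=\frac12d_o^2$. By the Laplacian comparison theorem, $\mu=N-\Delta\varphi$ is a nonnegative Radon measure. For large $R$, choose a smooth domain $\Omega$ with $B_R(o)\subset\Omega\subset B_{2R}(o)$. Let $W$ solve
\[
\Delta W=N\ \text{ in }\Omega,\qquad W=\varphi\ \text{ on }\partial\Omega .
\]
This approximation of the squared distance is taken from Cheeger-Colding \cite{CC}. We need only the following elementary estimate.

\begin{lem}\label{lem:poisson}
We have $W\le\varphi$ in $\Omega$, and $\int_\Omega(\varphi-W)=o(R^{N+2})$ as $R\to\infty$.
\end{lem}

\begin{proof}
The function $u=\varphi-W$ vanishes on $\partial\Omega$ and satisfies $-\Delta u=\mu$. So $u\ge0$.

Let $\zeta$ solve $-\Delta\zeta=1$ in $\Omega$ with zero boundary values, and choose $z$ with $d(o,z)=4R$. On $\Omega$ we have $2R\le d_z\le6R$ and, by Laplacian comparison, $\Delta d_z^{-N}\ge2Nd_z^{-N-2}$. Hence $\zeta+(6R)^{N+2}d_z^{-N}$ is subharmonic, and the maximum principle gives $\zeta\le C(N)R^2$. Therefore
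\[
\int_\Omega u=\int_\Omega\zeta\,d\mu\le C(N)R^2\,\mu(B_{2R}(o)).
\]

Let $\chi\ge0$ be a smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Then
\[
\mu(B_{2R}(o))\le\int\chi(d_o/R)\,d\mu
=\int_M\Big(N\chi(d_o/R)+\frac{d_o}R\,\chi'(d_o/R)\Big).
\]
Since $|B_{tR}(o)|/R^N\to\theta\omega_Nt^N$ for each $t>0$, the right side divided by $R^N$ tends to
\[
\theta N\omega_N\int_0^\infty(t^N\chi(t))'\,dt=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}{\rm(i)}]
Put $a=1-\frac1{2N}$ and $U=-aW$. Then
\[
\Delta U=-N+\tfrac12\le-(N-k)-\tfrac12 .
\]
Define $g$ as in Theorem \ref{thm:endpoint}. Let $R_1=R/(8N)$, and let $C$ be the closed ball of radius $R_1$ about $o$. We claim that, uniformly on $C$ as $R\to\infty$,
\begin{equation}\label{eq:gbounds}
\tfrac38d_o^2-o(R^2)\le-g\le Nd_o^2 .
\end{equation}

For the upper bound, $W\le\varphi$ and the triangle inequality give
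\[
-g(x)\le\max_{t\ge0}\Big(\frac a2\big(d_o(x)+t\big)^2-\frac12t^2\Big)
=\frac a{2(1-a)}\,d_o(x)^2\le Nd_o(x)^2 .
\]
For the lower bound, fix $\eta\in(0,1/2)$. For $x\in C$, the ball $B_{\eta R}(x)$ lies in $\Omega$ and has volume at least $\theta\omega_N(\eta R)^N$. By Lemma \ref{lem:poisson}, once $R$ is large, this ball contains a point $y$ with $W(y)\ge\varphi(y)-\eta R^2$. Using this $y$ in the definition of $g$, we get
\[
-g(x)\ge\frac a2\,d_o(x)^2-3\eta R^2 .
\]
Since $a\ge3/4$ and $\eta$ is arbitrary, \eqref{eq:gbounds} follows.

If $x\in C$ and $y\in\partial\Omega$, then $t=d_o(y)\ge R$, and
\[
\varrho(x,y)+U(y)\ge\frac12(t-R_1)^2-\frac a2t^2\ge\frac{t^2}{4N}-tR_1\ge\frac{R^2}{8N}.
\]
On the other hand, $g(x)\le o(R^2)$ by \eqref{eq:gbounds}. So for large $R$ all minimizers lie in $\Omega$, and Theorem \ref{thm:endpoint} applies. It gives a smooth function $\tilde g$ with $|\tilde g-g|\le1$ on $C$, such that all critical points of $-\tilde g$ in $C$ are nondegenerate and have index at most $k-1$.

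Choose a regular value $t_0\in(R_1^2/4,R_1^2/3)$ of $-\tilde g$. By \eqref{eq:gbounds}, for large $R$ the set $\{x\in C:-\tilde g(x)\le t_0\}$ lies in the interior of $C$ and contains the ball of radius $R_1/\sqrt{5N}$ about $o$. It is a compact smooth domain built from handles of index at most $k-1$. Letting $R\to\infty$ proves the first assertion. The second follows because every cycle has compact support.
\end{proof}

\section{Proof of the second part of Theorem \ref{thm:open}}\label{sec:open2}

We keep the assumptions of Section \ref{sec:open1} and use Section \ref{sec:closed} with $K=0$. All radii are now admissible, and $\vartheta(q,r)$ increases to $\log(1/\theta)$ as $r\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:open}{\rm(ii)}]
Since $\Theta\le\log(1/\theta)$, Proposition \ref{prop:content} gives $\cont(o,r)\le\theta^{-\gamma}$ for every $r$. Any finite-dimensional subspace of $\bigoplus_{i\le N-k}H_i(M;\F)$ is represented by cycles in some ball $B_r(o)$. Its dimension is then at most $\cont(o,r)$. This proves \eqref{eq:open}.

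Because $\vartheta(o,r)$ converges, there is $r_0$ such that \eqref{eq:conical} holds with $q=o$ for all $r\ge r_0$. Let $i\le N-k$. Repeated use of Lemma \ref{lem:conical} shows that every integral $i$-cycle in $M$ is homologous to a cycle in $B_{3r_0}(o)$. This ball lies in a compact smooth domain, whose homology is finitely generated. So $H_i(M;\Z)$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:type}]
If $k\le(N+1)/2$, every degree satisfies $i\le N-k$ or $i\ge k$. The first assertion therefore follows from the two parts of Theorem \ref{thm:open}.

The universal cover also has $\Ric_k\ge0$ and Euclidean volume growth, so for the second assertion we may assume that $M$ is simply connected. We use the theorem of Browder-Levine-Livesay \cite{BLL}: an open smooth manifold of dimension at least $6$ that has finitely generated integral homology and is simply connected at infinity is the interior of a compact manifold with boundary.

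It remains to check that $M$ is simply connected at infinity. Let $Q$ be a domain given by Theorem \ref{thm:open}(i) that contains a prescribed compact set. Reversing its handle decomposition shows that $M$ is obtained from the closure of $M\setminus Q$ by attaching handles of index at least $N-k+1\ge3$. Hence $M\setminus Q$ is connected and simply connected.
\end{proof}

\end{document}
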